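\documentclass{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}
\newenvironment{enumeratea}{\begin{enumerate}[\upshape(a)]}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\ded}{\operatorname{ded}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\trdeg}{\operatorname{tr\,deg}}
\newcommand{\CH}{\operatorname{CH}}
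\newcommand{\HH}{\operatorname{H}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\gen}{\mathrm{gen}}

\begin{document}

\title[The resolvent problem in several variables]{The resolvent problem
in several variables\\and Diophantine essential dimension of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least number of parameters in a system of polynomial
equations that is solvable over exactly the same fields as the general
homogeneous equation of degree $d$ in $n \ge 3$ variables, in
characteristic $0$. For $d \ge 3$ the answer is $\binom{n+d-1}{d} - n^2$,
except for plane cubics. In particular, no birational or stably birational
transformation removes any of the moduli of the general equation. For $n=2$
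the same question is the classical resolvent problem, which remains open.
The proof shows that the primitive cohomology of a generic hypersurface
embeds in the cohomology of every smooth projective variety with the same
splitting fields. We also prove a Genericity Theorem for this notion of
essential dimension, and give an application to the stable birational types
of unirational cubic hypersurfaces.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a base field $k$ of characteristic $0$. Let $K$ be the field generated
over $k$ by independent variables $a_{i_1, \dots, i_n}$, and let
$X_{\gen} \subset \PP^{n-1}_K$ be the hypersurface given by the general
equation of degree $d$,
\begin{equation} \label{e.generic}
\sum_{i_1 + \dots + i_n = d} a_{i_1, \dots, i_n}\, x_1^{i_1} \cdots x_n^{i_n} = 0 \, .
\end{equation}
How many parameters does this equation really involve?

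For $n = 2$ this is the resolvent problem of Klein and Chebotarev: simplify
the general polynomial of degree $d$ as far as possible by Tschirnhaus
transformations. Essential dimension was introduced by J.~Buhler and
Z.~Reichstein~\cite{br} in order to study it. The answer is $\ed_k S_d$.
Fractional linear transformations give $\ed_k S_d \le d-3$ for $d \ge 5$, and
it is a long-standing question whether non-linear transformations can ever do
better.

For $n \ge 3$, Reichstein and A.~Vistoli~\cite{rv} solved the problem in which
only \emph{linear} changes of coordinates are allowed. Outside a few small
cases their answer is $\binom{n+d-1}{d} - n^2 + \cd(\GL_n/\mu_d)$, where $\cd$
denotes canonical dimension. In this paper we remove the restriction to linear
transformations. In fact we allow the equation to be replaced by any system
of equations, in any number of unknowns, as long as the two are solvable over
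the same fields.

Here is the precise definition. Let $F/k$ be a field. Call two $F$-schemes
$X$ and $Y$ of finite type \emph{equivalent} if, for every field extension
$L/F$,
\[ X(L) \neq \emptyset \quad \Longleftrightarrow \quad Y(L) \neq \emptyset \, . \]
We say that $X$ \emph{weakly descends} to an intermediate field
$k \subset F_0 \subset F$ if it is equivalent to $Y_F$ for some $F_0$-scheme
$Y$ of finite type. The \emph{Diophantine essential dimension} $\ded_k X$ is
the least value of $\trdeg_k F_0$ for such a field $F_0$.

Birational or stably birational smooth projective varieties are equivalent,
but equivalence is much coarser: all varieties with a rational point are
equivalent to each other. For $n = 2$ one has $\ded_k X_{\gen} = \ed_k S_d$;
see Remark~\ref{rem.n=2}. Our main result settles all the other cases.

\begin{theorem} \label{thm.main}
Let $n \ge 3$ and $d \ge 3$, with $(n, d) \neq (3, 3)$. Then
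\begin{enumeratea}
\item $\ded_k X_{\gen} = \binom{n+d-1}{d} - n^2$;
\item $\ded_k X \le \binom{n+d-1}{d} - n^2$ for every smooth hypersurface $X$
of degree $d$ in $\PP^{n-1}$, over any extension of $k$.
\end{enumeratea}
\end{theorem}

At $n = 2$ this formula would read $d - 3$. The remaining cases are treated in
Remark~\ref{rem.n=2} and Section~\ref{sect.small}, with the following outcome.

\begin{center}
\vspace{0.2cm}
\begin{tabular}{|c|c|c|}
\hline
$n$ & $d$ & $\ded_k X_{\gen}$ \\ \hline
$\ge 2$ & $1$ & $0$ \\ \hline
$\ge 3$ & $2$ & $n-1$ \\ \hline
$3$ & $3$ & $3$ \\ \hline
$2$ & $\ge 2$ & $\ed_k S_d$ \\ \hline
\end{tabular}
\vspace{0.2cm}
\end{center}

We can also say which parameters are needed. Let $M = K^{\GL_n}$ be the field
of rational invariants of forms of degree $d$. For $d \ge 3$ it has
transcendence degree $\binom{n+d-1}{d} - n^2$ over $k$.

\begin{theorem} \label{thm.moduli}
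Let $n \ge 3$ and $d \ge 3$, with $(n, d) \neq (4, 3)$. Let $K'/K$ be a finite
extension whose degree is not divisible by $d$. If $(X_{\gen})_{K'}$ weakly
descends to $K_0 \subset K'$, then every element of $M$ is algebraic over $K_0$.
\end{theorem}

So the mere knowledge of the fields over which~\eqref{e.generic} has a solution
determines all its projective invariants, up to finite ambiguity. The
hypothesis on $K'$ cannot be dropped, since $X_{\gen}$ acquires a point over an
extension of degree $d$. The same method shows that the solvability
of~\eqref{e.generic} cannot be expressed as the triviality of a torsor under a
connected linear algebraic $k$-group (Corollary~\ref{cor.torsor}), and that
$\ded_k$ is additive on any number of independent general equations, even when
their degrees are coprime (Corollary~\ref{cor.product}).

The key step holds in much greater generality. Let $P$ be a smooth projective
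geometrically connected $k$-variety with a $k$-point, $E$ a vector bundle on
$P$ of rank $c < \dim P$, and $V \subset \HH^0(P, E)$ a subspace which
generates $E_x \oplus E_y$ for any two distinct geometric points $x, y$ of $P$.
Let $i \colon X \hookrightarrow P_{k(V)}$ be the zero locus of the generic
section, which we assume to be non-empty. Set $m = \dim P - c$ and
\[ \delta = \gcd \, \bigl\{ \deg (c_c(E) \cdot z) \mid z \in \CH_c(P) \bigr\} \, . \]
The \emph{vanishing cohomology} $\HH^m_{\van}(X)$ is the kernel of the Gysin
map $i_*$ on $\HH^m(X)$.

\begin{theorem} \label{thm.cohomology}
Suppose that $\delta \neq 1$. Let $Y$ be a smooth projective geometrically
connected variety over $k(V)$ which is equivalent to $X$. Then every rational
map $g \colon Y \dashrightarrow X$ induces an injection
$g^* \colon \HH^m_{\van}(X) \to \HH^m(Y)$.
\end{theorem}

For $X_{\gen}$ we have $\delta = d$, and the vanishing cohomology is the
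primitive cohomology. Theorem~\ref{thm.moduli} is obtained by combining a
variant of Theorem~\ref{thm.cohomology} with Griffiths' description of the
period map. Part (b) of Theorem~\ref{thm.main} follows from part (a) and the
next result. In contrast with the Genericity Theorem of~\cite{rv}, it needs
no hypothesis on automorphism groups.

\begin{theorem}[Genericity Theorem] \label{thm.genericity}
Let $T$ be a smooth connected $k$-variety with generic point $\eta$, and let
$\cX \to T$ be a smooth projective morphism with geometrically connected
fibers. Then $\ded_k \cX_\xi \le \ded_k \cX_\eta$ for every field $L/k$ and
every $\xi \in T(L)$.
\end{theorem}

The proof of Theorem~\ref{thm.cohomology} joins two known ideas. The first,
which goes back to M.~Rost, N.~Karpenko and A.~Merkurjev, is to study varieties
with the same splitting fields through correspondences of multiplicity one;
see~\cite{km, karpenko}. It has been applied chiefly to projective homogeneous
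varieties, whose Hodge structures do not vary. The second is the computation
of cycles on the square of a generic complete intersection by spreading them
out, as in the work of C.~Voisin~\cite{voisin-spread}; see also~\cite{flv}.

The closest earlier results concern stable birational equivalence over an
algebraically closed field. Variation of stable birational types of
hypersurfaces was first studied by E.~Shinder~\cite{shinder}.
Voisin~\cite{voisin-sb} shows, for instance for very general hypersurfaces in
$\PP^5$, that the absence of a cohomological decomposition of the diagonal
forces the primitive Hodge structure to appear in stably birational varieties,
and deduces Torelli theorems. Our argument in Section~\ref{sect.cubics} follows
the same principle. Very general hypersurfaces of degree at least $4$ are now
known not to be stably rational~\cite{hotchkiss, bbpz}, while for cubics of
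dimension at least $4$ this is open. Such results give no information about
$\ded_k$, because over an algebraically closed field all non-empty varieties
are equivalent. In the last section we show that cubics of every dimension
$\ge 3$ keep all their moduli up to stable birational equivalence over suitable
fields, including some over which they are unirational.

Two problems are left untouched. Our method needs $\dim X > 0$, so it says
nothing about $\ed_k S_d$. It also does not compute the term
$\cd(\GL_n/\mu_d)$ in the formula of~\cite{rv}, whose value is predicted
by~\cite{ckm}; that term is simply absent from Theorem~\ref{thm.main}.

\section{Preliminaries} \label{sect.prel}

We call a variety \emph{nice} if it is smooth, projective and geometrically
connected. For a nice variety $X$ over a field $F$ we write $\HH^j(X)$ for
$\HH^j_{\text{\'et}}(X_{\overline{F}}, \QQ_\ell)$, and we ignore Tate twists.

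\subsection{Equivalence}
By the Lang--Nishimura lemma, two nice $F$-varieties $X$ and $Y$ are equivalent
if and only if there are rational maps $X \dashrightarrow Y$ and
$Y \dashrightarrow X$. These maps need not be dominant.

\begin{lemma} \label{lem.nice}
Suppose that a nice $F$-variety $X$ weakly descends to $F_0$, and let $F_1$ be
the algebraic closure of $F_0$ in $F$. Then $X$ is equivalent to $Y_F$ for some
nice $F_1$-variety $Y$.
\end{lemma}

\begin{proof}
Let $X$ be equivalent to $Z_F$, with $Z$ of finite type over $F_1$. Since
$X$ has an $F(X)$-point, so does $Z$. Let $z \in Z$ be its image, and let $Y$ be
a smooth projective model of the residue field $F_1(z) \subset F(X)$. As $F_1$
is algebraically closed in $F(X)$, the variety $Y$ is nice. By construction
there is a rational map $X \dashrightarrow Y_F$. On the other hand $Z$ has a
point over $F(Y)$, hence so does $X$. This gives a rational map
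$Y_F \dashrightarrow X$.
\end{proof}

\begin{remark} \label{rem.n=2}
For $n = 2$ we have $X_{\gen} = \Spec L$, where $L/K$ is the generic field
extension of degree $d$. Suppose that $X_{\gen}$ is equivalent to $Z_K$, with
$Z$ defined over a subfield $K_0$ that is algebraically closed in $K$. Let
$z \in Z$ be the image of an $L$-point, and let $L_0$ be the algebraic closure
of $K_0$ in $K_0(z)$. The field $L_0 \otimes_{K_0} K$ embeds in $L$. Conversely
$L$ embeds in the fraction field of $K_0(z) \otimes_{K_0} K$, in which
$L_0 \otimes_{K_0} K$ is the algebraic closure of $K$. Hence
$L \simeq L_0 \otimes_{K_0} K$. Thus $\ded_k X_{\gen}$ is the essential
dimension of $L/K$, which is $\ed_k S_d$ by~\cite{br}.
\end{remark}

\subsection{Correspondences} \label{sect.corr}
Let $X$ and $Y$ be nice $F$-varieties. By a \emph{correspondence} from $X$ to
$Y$ we mean a class $\alpha \in \CH_{\dim X}(X \times Y)$. It induces maps
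\[ \alpha^* \colon \HH^j(Y) \longrightarrow \HH^j(X), \qquad
\alpha^*(y) = \mathrm{pr}_{1*}(\alpha \cdot \mathrm{pr}_2^* \, y), \]
and $(\beta \circ \alpha)^* = \alpha^* \circ \beta^*$;
see~\cite[Chapter 16]{fulton}. The \emph{multiplicity} of $\alpha$ is the
integer defined by $\mathrm{pr}_{1*} \alpha = \mult(\alpha) [X]$. Equivalently,
$\alpha^*$ is multiplication by $\mult(\alpha)$ on $\HH^0$. Thus multiplicities
multiply under composition. The closure $\Gamma_f$ of the graph of a rational
map $f$ has multiplicity $1$, and we write $f^*$ for $\Gamma_f^*$.

Let $F'/F$ be a finite extension and $\gamma$ a correspondence from $X_{F'}$ to
itself. We denote by $N\gamma$ its push-forward to $X \times X$. Over
$\overline{F}$ the class $N \gamma$ becomes the sum of the conjugates of
$\gamma$. In particular $\mult(N\gamma) = [F' : F] \mult(\gamma)$.

\subsection{Periods of hypersurfaces}
In this subsection $k = \CC$. Let $B$ be the space of forms of degree $d$ in
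$n$ variables defining smooth hypersurfaces, and let $\VV$ be the variation of
rational Hodge structure on $B$ given by primitive cohomology in degree
$m = n-2$. The following facts are classical.

\begin{lemma} \label{lem.periods}
Let $n \ge 3$ and $d \ge 3$, with $(n, d) \neq (4, 3)$.
\begin{enumeratea}
\item At every point of $B$, the kernel of the differential of the period map
of $\VV$ is the tangent space to the $\GL_n$-orbit.
\item Every subgroup of finite index in $\pi_1(B)$ acts irreducibly on the
fiber of $\VV$.
\end{enumeratea}
\end{lemma}

\begin{proof}
(a) Let $R$ be the Jacobian ring of a form in $B$. The normal space to the
orbit is $R_d$. By Griffiths' theorem the Hodge component of type $(m-q, q)$ is
$R_{(q+1)d - n}$, and the differential of the period map is given, up to
non-zero constants, by multiplication in $R$. By Macaulay's theorem,
$R_d \to \Hom(R_a, R_{a+d})$ is injective when $a \ge 0$ and
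$a + d \le n(d-2)$. For these results see~\cite[Chapter 6]{voisin-book}.

Take $a \equiv -n \pmod d$ with $0 \le a \le d-1$. We check that
$a + d \le n(d-2)$. If $n = 3$, then $a + d = 2d - 3 \le 3(d-2)$. If $n \ge 4$
and $d \ge 4$, then $a + d \le 2d-1 \le 4(d-2)$. If $n \ge 5$ and $d = 3$, then
$a + d \le 5 \le n$.

(b) By~\cite[Th\'eor\`eme 4.4.1]{deligne}, or by~\cite{beauville}, the
monodromy group is either finite or Zariski dense in the symplectic or
orthogonal group of the intersection form. If it were finite, the period map
would be constant by the theorem of the fixed part, contradicting~(a). In the
orthogonal case the rank of $\VV$ is greater than $2$. So in both cases the
identity component of the Zariski closure acts irreducibly.
\end{proof}

\section{The genericity theorem} \label{sect.genericity}

Theorem~\ref{thm.genericity} reduces to the following statement about discrete
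valuation rings.

\begin{lemma} \label{lem.dvr}
Let $R$ be a discrete valuation ring containing $k$, with fraction field $F$
and residue field $\kappa$. Let $\cX$ be a smooth projective $R$-scheme with
geometrically connected fibers. Then $\ded_k \cX_\kappa \le \ded_k \cX_F$.
\end{lemma}

\begin{proof}
Set $e = \ded_k \cX_F$. By Lemma~\ref{lem.nice}, $\cX_F$ is equivalent to $Y_F$,
where $Y$ is a nice variety over a subfield $F_0$ with $\trdeg_k F_0 = e$.

We claim that there are a $k$-isomorphism $\widehat{R} \simeq \kappa[[t]]$ and
a subfield $k \subset \kappa_1 \subset \kappa$ such that
\[ F_0 \subset \kappa_1((t)) \quad \text{and} \quad \trdeg_k \kappa_1 \le e \, . \]
Recall that in characteristic $0$ every subfield of $\widehat{R}$ is contained
in a coefficient field. If the valuation is trivial on $F_0$, choose a
coefficient field containing $F_0$ and take $\kappa_1 = F_0$. Otherwise the
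completion of $F_0$ is $\kappa_0((s))$, where $k \subset \kappa_0$ and
$\trdeg_k \kappa_0 \le e - 1$. Choose a coefficient field of $\widehat{R}$
containing $\kappa_0$. After changing the uniformizer $t$ we have $s = u t^j$
with $u \in \kappa^*$ and $j \ge 1$. Take $\kappa_1 = \kappa_0(u)$. This proves
the claim.

By resolution of singularities, $Y_{\kappa_1((t))}$ has a regular proper flat
model $\cY$ over $\kappa_1[[t]]$. Let $Z$ be the smooth locus of its special
fiber. This is a $\kappa_1$-scheme of finite type. For any field $L/\kappa_1$,
the map $\kappa_1[[t]] \to L[[t]]$ is flat with geometrically regular fibers,
so $\cY_{L[[t]]}$ is regular. Therefore its sections pass through the smooth
locus. By properness and Hensel's lemma, $Y(L((t)))$ is non-empty if and only
if $Z(L)$ is. For every field $L/\kappa$ we now have
\[ \cX_\kappa(L) \neq \emptyset \iff \cX_F\bigl(L((t))\bigr) \neq \emptyset
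\iff Y\bigl(L((t))\bigr) \neq \emptyset \iff Z(L) \neq \emptyset \, , \]
where the first step again uses properness and Hensel's lemma. Thus
$\cX_\kappa$ weakly descends to $\kappa_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.genericity}]
Extending scalars cannot increase $\ded_k$, so we may assume that $L$ is the
residue field of a point $x \in T$. A regular system of parameters at $x$
defines a chain of specializations from $\eta$ to $x$, each step of which is
given by a discrete valuation ring. Apply Lemma~\ref{lem.dvr} to each step.
\end{proof}

\section{Correspondences on a generic zero locus} \label{sect.zero-locus}

Let $P$, $E$, $V$, $X$, $m$ and $\delta$ be as in the paragraph preceding
Theorem~\ref{thm.cohomology}, and write $K = k(V)$. Since $V$ generates $E$
and the characteristic is $0$, the scheme $X$ is smooth of pure dimension
$m \ge 1$. Consider
\[ W = \bigl\{ (s, x, y) \in V \times P \times P \mid
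x \neq y, \ s(x) = 0, \ s(y) = 0 \bigr\} \, . \]
By our hypothesis on $V$, this is a vector bundle over
$(P \times P) \smallsetminus \Delta_P$. The generic fiber of $W \to V$ is
$(X \times X) \smallsetminus \Delta_X$. It follows that $X \times X$ is
irreducible, so $X$ is nice.

\begin{lemma} \label{lem.cycles}
Let $\gamma$ be a correspondence from $X$ to itself, defined over $K$.
\begin{enumeratea}
\item There are $\lambda \in \ZZ$ and $\theta \in \CH^m(P \times P)$ such that
$\gamma = \lambda \Delta_X + \theta|_{X \times X}$.
\item The map $\gamma^*$ is multiplication by $\lambda$ on $\HH^m_{\van}(X)$.
\item $\lambda \equiv \mult(\gamma) \pmod \delta$.
\end{enumeratea}
\end{lemma}

\begin{proof}
(a) The pull-back maps
\[ \CH^m(P \times P) \to \CH^m\bigl((P \times P) \smallsetminus \Delta_P\bigr)
\to \CH^m(W) \to \CH^m\bigl((X \times X) \smallsetminus \Delta_X\bigr) \]
are surjective. Indeed, the first is restriction to an open subset, the second
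is pull-back to a vector bundle, and the third is restriction to a generic
fiber. So we can choose $\theta$ such that $\gamma - \theta|_{X \times X}$
vanishes away from the diagonal. By the localization sequence this difference
comes from $\CH_m(\Delta_X) = \ZZ$.

(b) By the projection formula, for $a \in \HH^j(X)$ we have
\begin{equation} \label{e.projection}
(\theta|_{X \times X})^*(a) =
i^* \, \mathrm{pr}_{1*} \bigl( \theta \cdot \mathrm{pr}_2^* \, i_* a \bigr) \, .
\end{equation}
This is zero when $i_* a = 0$.

(c) Put $a = 1$ in~\eqref{e.projection}. Since $i_* 1 = c_c(E)$, the
multiplicity of $\theta|_{X \times X}$ is the integer
$\mathrm{pr}_{1*}(\theta \cdot \mathrm{pr}_2^* \, c_c(E)) \in \CH^0(P)$.
Restricting to a point $x_0 \in P(k)$, we see that it equals
$\deg(\theta|_{\{x_0\} \times P} \cdot c_c(E))$. This is divisible by $\delta$,
because $\theta|_{\{x_0\} \times P}$ lies in $\CH^m(P) = \CH_c(P)$.
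\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.cohomology}]
Choose a rational map $f \colon X \dashrightarrow Y$. The correspondence
$\Gamma_g \circ \Gamma_f$ has multiplicity $1$. By Lemma~\ref{lem.cycles},
$f^* \circ g^*$ acts on $\HH^m_{\van}(X)$ as multiplication by an integer
$\lambda \equiv 1 \pmod \delta$. As $\delta \neq 1$, we have $\lambda \neq 0$.
\end{proof}

We will also need a version over finite extensions of $K$.

\begin{proposition} \label{prop.finite}
Let $K'/K$ be a finite extension whose degree is not divisible by $\delta$, and
suppose that $\HH^m_{\van}(X) \neq 0$. Let $Y$ be a nice $K'$-variety
equivalent to $X_{K'}$. Then for every rational map
$g \colon Y \dashrightarrow X_{K'}$, the map $g^*$ is non-zero on
$\HH^m_{\van}(X)$.
\end{proposition}

\begin{proof}
Choose $f \colon X_{K'} \dashrightarrow Y$ and set
$\gamma = \Gamma_g \circ \Gamma_f$. If $g^*$ vanishes on $\HH^m_{\van}(X)$, then
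so does $\gamma^*$. This subspace is stable under $\Gal(\overline{K}/K)$, so
every conjugate of $\gamma$ acts on it as zero, and hence so does $N\gamma$. By
Lemma~\ref{lem.cycles}, $\mult(N\gamma) = [K' : K]$ is divisible by $\delta$,
a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm.main} and~\ref{thm.moduli}}
\label{sect.proof}

We now take $P = \PP^{n-1}$, $E = \mathcal{O}(d)$ and $V = \HH^0(P, E)$. Then
$X = X_{\gen}$, $m = n-2$ and $\delta = d$. The next proposition converts
information about cohomology into information about fields of definition.

\begin{proposition} \label{prop.hodge}
Let $n \ge 3$ and $d \ge 3$, with $(n, d) \neq (4, 3)$. Let $L/K$ be a finitely
generated extension, $k \subset K_0 \subset L$ a subfield, and $Y$ a nice
$K_0$-variety. Suppose that there is a correspondence $\beta$ from $Y_L$ to
$X_L$ such that $\beta^*$ is non-zero on $\HH^m_{\van}(X)$. Then every element
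of $M$ is algebraic over $K_0$.
\end{proposition}

\begin{proof}
All the data are defined over a finitely generated subfield of $k$. Neither the
hypothesis nor the conclusion is affected by extending the field of constants.
So we may assume that $k = \CC$ and use singular cohomology.

Choose smooth connected varieties $T$ and $S$ with function fields $L$ and
$K_0$. After shrinking them, the inclusions $K \subset L \supset K_0$ give smooth
morphisms
\[ B \xleftarrow{\ \rho\ } T \xrightarrow{\ \pi\ } S \, , \]
and $Y$ extends to a smooth projective family over $S$. Let $\WW$ be the
variation of Hodge structure on $S$ given by the $m$-th cohomology of this
family. Spreading out $\beta$, we obtain a non-zero morphism of variations of
Hodge structure
\[ \beta^* \colon \rho^* \VV \longrightarrow \pi^* \WW \, . \]
Since $\rho$ is dominant, the image of $\pi_1(T)$ in $\pi_1(B)$ has finite
index. By Lemma~\ref{lem.periods}(b), $\beta^*$ is injective.

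Let $\Phi$ be a connected component of a fiber of $\pi$. The variation
$\pi^* \WW$ is constant on $\Phi$. The local system $\rho^* \VV|_\Phi$ is
contained in it, so it is constant as well. Morphisms of Hodge structures are
strict, so the Hodge filtration of $\rho^* \VV|_\Phi$ is induced by that of
$\pi^* \WW|_\Phi$. Thus the period map of $\rho^* \VV$ is constant on $\Phi$.

By Lemma~\ref{lem.periods}(a), the differential of $\rho$ sends $\ker d\pi$ into
the tangent spaces to the $\GL_n$-orbits. Hence $dh$ vanishes on $\ker d\pi$
for every $h \in M$. In other words, $dh = 0$ in $\Omega_{L/K_0}$. In
characteristic $0$ this means that $h$ is algebraic over $K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.moduli}]
We may replace $K_0$ by its algebraic closure in $K'$. By Lemma~\ref{lem.nice},
$X_{K'}$ is equivalent to $Y_{K'}$ for a nice $K_0$-variety $Y$. Choose a
rational map $g \colon Y_{K'} \dashrightarrow X_{K'}$. By
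Proposition~\ref{prop.finite}, $g^*$ is non-zero on $\HH^m_{\van}(X)$. Now apply
Proposition~\ref{prop.hodge} with $L = K'$ and $\beta = \Gamma_g$.
\end{proof}

The period map of cubic surfaces is constant, so they need a separate argument.

\begin{lemma} \label{lem.cubic-surface}
If $(n, d) = (4, 3)$, then $\ded_k X_{\gen} \ge 4$.
\end{lemma}

\begin{proof}
Let $X$ be equivalent to $Y_K$, where $Y$ is a nice variety over
$K_0 \subset K$. As above, we may assume that $k = \CC$. By
Theorem~\ref{thm.cohomology}, $\HH^2_{\van}(X)$ is a subrepresentation of
$\HH^2(Y)$. Hence the absolute Galois group $\Gal(K)$ acts on
$\HH^2_{\van}(X)$ through its image in $\Gal(K_0)$.

Consider the Cayley cubic
$x_1 x_2 x_3 + x_1 x_2 x_4 + x_1 x_3 x_4 + x_2 x_3 x_4 = 0$. It has four nodes,
which are smoothed independently by the monomials $x_1^3, \dots, x_4^3$. So
there are formal coordinates $t_1, \dots, t_{20}$ at this point of $V$ in which
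the discriminant is $t_1 t_2 t_3 t_4 = 0$. By the Picard--Lefschetz formula,
the local monodromy group on $\HH^2_{\van}(X)$ is generated by reflections in
four mutually orthogonal roots. It is therefore isomorphic to $(\ZZ/2)^4$.

Use these coordinates to embed $K$ in $\Omega = \CC((t_1)) \cdots ((t_{20}))$.
Then $\Gal(\Omega)$ maps onto the local monodromy group. This surjection
factors through the image of $\Gal(\Omega)$ in $\Gal(K_0)$, which is $\Gal(F)$,
where $F$ is the algebraic closure of $K_0$ in $\Omega$. The field $F$ is
henselian with residue field $\CC$. Its value group is a subgroup of
$\ZZ^{20}$, of rank $r \le \trdeg_\CC K_0$ by Abhyankar's inequality. Thus
$\Gal(F) \simeq \widehat{\ZZ}^{\, r}$, and so $4 \le r \le \trdeg_\CC K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
The lower bound in (a) follows from Theorem~\ref{thm.moduli} with $K' = K$, and
from Lemma~\ref{lem.cubic-surface} when $(n, d) = (4, 3)$.

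For the upper bound, note that under our hypotheses $\PGL_n$ acts generically
freely on $\PP(V)$; see~\cite{mm} and~\cite[Section 3]{rv}. So some dense
invariant open subset $U \subset \PP(V)$ is a $\PGL_n$-torsor over a variety
with function field $M$. The universal hypersurface over $U$ is
$\PGL_n$-equivariant, so it descends along this torsor. Thus $X_{\gen}$ is
isomorphic to a variety defined over $M$, and
$\ded_k X_{\gen} \le \trdeg_k M = \binom{n+d-1}{d} - n^2$.

Part (b) follows from part (a) and Theorem~\ref{thm.genericity}, applied to the
universal family of smooth hypersurfaces.
\end{proof}

\begin{remark}
The model of $X_{\gen}$ over $M$ is a divisor in a Severi--Brauer variety
rather than in a projective space. Splitting this Severi--Brauer variety
accounts for the term $\cd(\GL_n/\mu_d)$ in~\cite{rv}.
\end{remark}

\begin{corollary} \label{cor.torsor}
Let $n$ and $d$ be as in Theorem~\ref{thm.moduli}. Then $X_{\gen}$ is not
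equivalent to
\begin{enumeratea}
\item any nice $K$-variety $Y$ such that $Y_{\overline{K}}$ is defined over
$\overline{k}$; in particular, to any projective homogeneous variety;
\item any torsor over $K$ under a connected linear algebraic $k$-group $G$.
\end{enumeratea}
\end{corollary}

\begin{proof}
(a) Suppose that it is. For a suitable finite extension $L/K$, the variety
$Y_L$ is defined over a subfield $K_0 \subset L$ that is finite over $k$. By
Theorem~\ref{thm.cohomology} and Proposition~\ref{prop.hodge}, $M$ is algebraic
over $k$. This is false.

(b) Twist a smooth projective $G$-equivariant compactification of $G$ by the
torsor. The result is a nice variety $Y$ as in (a), containing the torsor as a
dense open subset. If the torsor is equivalent to $X_{\gen}$, then there are
rational maps in both directions between $Y$ and $X_{\gen}$,
contradicting~(a).
\end{proof}

\begin{corollary} \label{cor.product}
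Let $X_1, \dots, X_r$ be generic hypersurfaces with independent coefficients,
where $X_j$ has degree $d_j \ge 3$ in $n_j \ge 3$ variables and
$(n_j, d_j) \neq (3, 3), (4, 3)$. Then, over the field $L$ generated by all
the coefficients,
\[ \ded_k (X_1 \times \dots \times X_r) =
\sum_{j=1}^r \left( \binom{n_j + d_j - 1}{d_j} - n_j^2 \right) . \]
\end{corollary}

\begin{proof}
Let $M_j \subset L$ be the field of invariants of $X_j$. The product is defined
over the compositum $M_1 \cdots M_r$, whose transcendence degree is the stated
sum.

Conversely, suppose that the product is equivalent to $Y_L$, where $Y$ is a nice
variety over $K_0 \subset L$. Choose rational maps
$g_j \colon Y_L \dashrightarrow X_j$. Fix $j$, and let $k_j$ be the function
field of the product of the other factors, taken over the field generated by
their coefficients. Over the compositum $k_j L$, the variety $Y$ is equivalent
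to $X_j$, and $X_j$ is the generic hypersurface relative to the base field
$k_j$. By Theorem~\ref{thm.cohomology} over $k_j$, the map $g_j^*$ is injective
on vanishing cohomology. Since $g_j$ is defined over $L$,
Proposition~\ref{prop.hodge}, applied over the original base field $k$, shows
that $M_j$ is algebraic over $K_0$. This holds for every $j$, which gives the
lower bound.
\end{proof}

\section{Small $n$ and $d$} \label{sect.small}

A hyperplane has a rational point, so $\ded_k X_{\gen} = 0$ for $d = 1$. It
remains to treat quadrics and plane cubics.

\begin{proposition} \label{prop.small} \hfil
\begin{enumeratea}
\item If $d = 2$ and $n \ge 3$, then $\ded_k X_{\gen} = n - 1$.
\item If $(n, d) = (3, 3)$, then $\ded_k X_{\gen} = 3$.
\end{enumeratea}
\end{proposition}

\begin{proof}
In both cases the upper bound is attained by a linear change of coordinates:
by diagonalization in (a), and by~\cite{bf} in (b). For the lower bounds we may
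assume that $k$ is algebraically closed.

\smallskip
(a) Set $r = n - 1 \ge 2$. By Theorem~\ref{thm.genericity} it is enough to
consider the quadric $Q$ given by
\[ x_0^2 = t_1 x_1^2 + \dots + t_r x_r^2 \]
over $F = k(t_1, \dots, t_r)$. Suppose that $Q$ is equivalent to $Y_F$, where
$Y$ is defined over a subfield $F_0$ with $\trdeg_k F_0 < r$. After enlarging
$F_0$ we may assume that $\trdeg_k F_0 = r - 1$.

Let $v$ be a monomial valuation of $F/k$ for which the real numbers $v(t_j)$
are linearly independent over $\QQ$. Its value group $\Lambda \simeq \ZZ^r$ is
dense in $\RR$. Let $F^h$ be the henselization. The values of
$1, t_1, \dots, t_r$ are distinct modulo $2\Lambda$, so $Q(F^h) = \emptyset$.

By Abhyankar's inequality for $F/F_0$ and $F_0/k$, the group
$\Lambda_0 = v(F_0^*)$ has rank $r-1$. Let $F_1$ be the algebraic closure of
$F_0$ in $F^h$. Units of $F^h$ have roots of all orders in $F^h$, so the value
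group of $F_1$ is $\Lambda_1 = \Lambda \cap \QQ \Lambda_0$. Write
$\Lambda_1 = \ker w$, with $w \colon \Lambda \to \ZZ$ surjective, and choose $j$
such that $w(v(t_j))$ is odd. Put $L = F^h(\sqrt{t_j})$. Then
$Q(L) \neq \emptyset$, hence $Y(L) \neq \emptyset$.

By the choice of $j$, the value group of $L$ is $\Lambda_1 \oplus \ZZ \, v(z)$
for some $z \in L$. Thus $L$ is a henselian immediate algebraic extension of
$F_1(z)$. As the residue characteristic is $0$, it is the henselization of
$F_1(z)$.

Choose $z_1, z_2, \ldots \in F^h$ with $v(z_i) \to v(z)$ in $\RR$. Let
$\widetilde{z}$ be the class of this sequence in a non-principal ultrapower
$\widetilde{F}$ of $F^h$. For $a \in F_1^*$ and a non-zero integer $e$, the real
number $v(a) + e \, v(z)$ is non-zero, so $v(a) + e \, v(\widetilde{z})$ has the
same sign. Therefore $z \mapsto \widetilde{z}$ defines an embedding of valued
fields $F_1(z) \to \widetilde{F}$ over $F_1$. Since $\widetilde{F}$ is
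henselian, this embedding extends to $L$. Hence
$Y(\widetilde{F}) \neq \emptyset$, and so $Y(F^h) \neq \emptyset$ by \L o\'s's
theorem. This contradicts $Q(F^h) = \emptyset$.

\smallskip
(b) Suppose that $X = X_{\gen}$ weakly descends to $K_0$, with
$\trdeg_k K_0 \le 2$. By Theorem~\ref{thm.moduli}, the $j$-invariant of $X$ is
algebraic over $K_0$. Let $k'$ be the algebraic closure of $k(j)$ in
$\overline{K}$. Then $\trdeg_{k'} K_0 k' \le 1$.

Choose a cubic form over $k'$ with this $j$-invariant. Let $C$ be its zero
locus, viewed as an elliptic curve, and let $S \subset \GL_3(k')$ be the
stabilizer of the form. The smooth cubic forms with this $j$-invariant make up
a single orbit, so $K k' = k'(\GL_3)^S$. Let $H \subset S$ be the subgroup
acting on $C$ by translations. Then $H/\mu_3 = C[3]$. Set
\[ F = k'(\GL_3)^H \quad \text{and} \quad F' = k'(\GL_3)^{\mu_3} \, . \]
The curve $X_F$ is the $C$-torsor induced by the $C[3]$-Galois extension
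$F'/F$.

By Lemma~\ref{lem.nice} there are a field $F_0$, algebraically closed in $F$,
with $\trdeg_{k'} F_0 \le 1$, a nice $F_0$-variety $Y$, and a rational map
$Y_F \dashrightarrow X_F$. This map factors through the Albanese torsor of
$Y_F$. So $X_F$ is the push-forward of that torsor along a homomorphism
$\mathrm{Alb}(Y)_F \to C_F$. By Chow's theorem (see~\cite{conrad}), this
homomorphism is defined over $F_0$. Hence the class of $X_F$ comes from
$\HH^1(F_0, C)$, and therefore from $\HH^1(F_0, C[e])$ for some integer $e$
divisible by $3$.

The field $F$ is unirational over $k'$, so $C(F) = C(k')$ is divisible. Thus
$\HH^1(F, C[e]) \to \HH^1(F, C)$ is injective. It follows that the surjection
$\Gal(F) \to C[3]$ defining $F'$ factors through $\Gal(F_0)$. Consequently
$(\ZZ/3)^2$ acts faithfully on a subfield of $F' \subset k'(\GL_3)$ of
transcendence degree at most $1$ over $k'$. By L\"uroth's theorem,
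$(\ZZ/3)^2$ embeds in $\PGL_2(k')$, which is impossible.
\end{proof}

\section{Cubic hypersurfaces with rational points} \label{sect.cubics}

Once a variety has a rational point, its Diophantine essential dimension is
$0$. Its stable birational type may still depend on parameters. In this section
we show that this happens for cubics in every dimension $\ge 3$, and that no
moduli are lost.

Let $X$ be a nice variety. Its \emph{torsion order} is the non-negative
generator of the ideal of integers $e$ for which $e \Delta_X$ is rationally
equivalent to a cycle supported on $(D \times X) \cup (X \times Z)$, with $D$ a
proper closed subset and $Z$ a finite set of closed points.
A.~Chatzistamatiou and M.~Levine~\cite{cl} proved that the generic cubic
hypersurface of dimension at least $2$, over the field $K$ generated by its
coefficients, has torsion order $6$.

\begin{theorem} \label{thm.cubics}
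Let $d = 3$ and $n \ge 5$, and let $K'/K$ be a finite extension whose degree is
not divisible by $6$. Suppose that $(X_{\gen})_{K'}$ is stably birational to
$Y_{K'}$, where $Y$ is a geometrically integral variety over an intermediate
field $k \subset K_0 \subset K'$. Then every element of $M$ is algebraic over
$K_0$. In particular,
\[ \trdeg_k K_0 \ge \binom{n+2}{3} - n^2 = \binom{n}{3} \, . \]
\end{theorem}

The theorem applies, for example, to the cubic extension $K'$ obtained by
intersecting $X_{\gen}$ with a line. Over this field $X_{\gen}$ has a rational
point, and so it is unirational by~\cite{kollar}.

\begin{proof}
Write $X = X_{\gen}$. We may assume that $Y$ is nice. Take a birational map
between $X \times \PP^a$ and $Y \times \PP^b$ over $K'$. Composing its graph and
the transposed graph with sections and projections, we obtain correspondences
$\alpha$ from $X_{K'}$ to $Y_{K'}$ and $\beta$ from $Y_{K'}$ to $X_{K'}$. The
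composite $\gamma = \beta \circ \alpha$ acts as the identity on $\CH_0(X_L)$ for
every field $L/K'$; see~\cite[Example 16.1.11]{fulton}. Applying this to the
generic point of $X_{K'}$, we find that $\gamma - \Delta_X$ is represented by a
cycle which does not dominate the first factor. The same is then true of
$N\gamma - [K' : K] \Delta_X$.

Suppose that $\beta^*$ vanishes on $\HH^m_{\van}(X)$. As in the proof of
Proposition~\ref{prop.finite}, $N\gamma$ then acts as zero on this space. By
Lemma~\ref{lem.cycles}, $N\gamma$ is the restriction of a class on
$\PP^{n-1} \times \PP^{n-1}$. In other words, it is an integral combination of
the classes $h^i \times h^{m-i}$, where $h$ is the hyperplane class. For $i > 0$
these are supported on $D \times X$, with $D$ a hyperplane section. For $i = 0$
the class is supported on $X \times Z$, with $Z$ finite. So the torsion order of
$X$ divides $[K' : K]$, contrary to our hypothesis.

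Therefore $\beta^*$ is non-zero on $\HH^m_{\van}(X)$, and
Proposition~\ref{prop.hodge} completes the proof.
\end{proof}

\end{document}
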